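\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\ba}{\mathbf a}
\newcommand{\sN}{\mathsf N}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\I}{\operatorname{Id}}

\begin{document}

\title[The Euler--Boussinesq equations beyond the exponent $1/3$]{Onsager type theorems for the two-dimensional Euler--Boussinesq equations beyond the exponent $1/3$}
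\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weak solutions of the inviscid Euler--Boussinesq system on $\T^2$ with velocity in $C^\alpha$ and temperature in $C^\beta$. We construct non-trivial solutions with compact temporal support in two regimes. The first is $\alpha<1/3$, $\alpha+2\beta<1$, where the bound on $\beta$ is sharp. The second has $\alpha>1/2$ and $\beta>0$; these solutions lie beyond the Onsager exponent and satisfy the energy balance. We also prove that the Yaglom threshold $\alpha+2\beta=1$ for conservation of the temperature norms is not sharp when $\alpha>3/5$. The constructions combine a Newton--Nash iteration with buoyancy-driven shear waves and the Orr mechanism.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Euler--Boussinesq system
\begin{equation}\label{EB}
\begin{cases}
\pa_t v+\div(v\otimes v)+\na p=\theta e_2,\\
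\div v=0,\\
\pa_t\theta+\div(v\theta)=0,
\end{cases}
\end{equation}
for a velocity $v$, a pressure $p$ and a temperature $\theta$ on $\T^2=\R^2/(2\pi\Z)^2$, with $e_2=(0,1)^T$. The size of the torus can be changed by scaling. By a weak solution we mean a continuous pair $(v,\theta)$ that satisfies \eqref{EB} in distributions for some $p$. Smooth solutions obey
\begin{align}
\tfrac12\|v(t)\|_{L^2}^2-\tfrac12\|v(t')\|_{L^2}^2&=\int_{t'}^t\int_{\T^2}\theta v_2,\label{energy}\\
\|\theta(t)\|_{L^r}&=\|\theta(t')\|_{L^r},\qquad 1\le r\le\infty.\label{norms}
\end{align}

For the Euler equations, where $\theta=0$, Onsager \cite{Ons} predicted that $1/3$ is the critical H\"older exponent for \eqref{energy}. Conservation above $1/3$ was proved by Constantin, E and Titi \cite{CET}. Following the convex integration scheme of De Lellis and Sz\'ekelyhidi \cite{DS}, non-conservation below $1/3$ was proved by Isett \cite{Is} in three dimensions and by Giri and Radu \cite{GR} in two.

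The system \eqref{EB} has two exponents. Let $v\in L^\infty_tC^\alpha_x$ and $\theta\in L^\infty_tC^\beta_x$. The argument of \cite{CET} gives \eqref{energy} if $\alpha>1/3$, and \eqref{norms} if $\alpha+2\beta>1$; see also \cite{DEIJ}. The line $\alpha+2\beta=1$ is Yaglom's relation. For passive scalars its sharpness was established by Colombo, Crippa and Sorella \cite{CCS} in time-integrated classes, and by Burczak, Sz\'ekelyhidi and Wu \cite{BSW} uniformly in time for $\alpha<1/3$. In these works the scalar does not act on the velocity.

For the coupled system, Tao and Zhang \cite{TZ} found compactly supported solutions with $\alpha<1/28$ and $\beta<1/25$. Miao, Nie and Ye \cite{MNY} showed on $\T^3$ that $1/3$ is the threshold on the diagonal $\alpha=\beta$. The two-dimensional case is due to Koley.

\begin{thm}[Koley \cite{Ko}]\label{koley}
For each $\gamma<1/3$, the system \eqref{EB} has a non-trivial weak solution with compact temporal support and $v,\theta\in C^\gamma(\R\times\T^2)$.
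\end{thm}

We show that either field can be taken past $1/3$.

\begin{thm}[\textbf{Main Theorem}]\label{main}
The system \eqref{EB} has a non-trivial weak solution $(v,\theta)\in C^\alpha(\R\times\T^2)\times C^\beta(\R\times\T^2)$ with compact temporal support in each of the following cases.
\begin{itemize}
\item[(a)] $0\le\alpha<1/3$, $\beta\ge0$ and $\alpha+2\beta<1$. The solution violates both \eqref{energy} and \eqref{norms}.
\item[(b)] $\alpha=\frac12+\varepsilon_0$ and $\beta=\varepsilon_0$, where $\varepsilon_0>0$ is an absolute constant. The solution satisfies \eqref{energy} and violates \eqref{norms}.
\end{itemize}
\end{thm}

Part (a) contains Theorem \ref{koley}. Up to the boundary, it gives every pair of exponents for which both identities can fail. Part (b) shows that a fluid at rest can start moving while its velocity stays well above the Onsager regularity. Convex integration above $1/3$ was carried out by Bulut, Huynh and Palasek \cite{BHP} for the Euler equations with an external force. There is no external force in part (b).

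It is natural to conjecture that \eqref{norms} can fail whenever $\alpha+2\beta<1$. This is false.

\begin{thm}\label{rigid}
Let $3/5<\alpha<1$ and
\[
\beta>\beta_*(\alpha):=\frac{(1-\alpha)(3-2\alpha)}{3+\alpha}.
\]
Then every weak solution of \eqref{EB} with $v\in L^\infty_tC^\alpha_x$ and $\theta\in L^\infty_tC^\beta_x$ satisfies \eqref{norms}.
\end{thm}

For $\alpha\in(0,1)$ we have $\beta_*(\alpha)<(1-\alpha)/2$ exactly when $\alpha>3/5$. The two curves meet at $(3/5,1/5)$, which is the Bolgiano--Obukhov scaling of buoyancy-driven turbulence \cite{Bo}. We do not determine the sharp threshold for $\alpha\ge1/3$. The constant $\varepsilon_0$ given by our proof is very small, and we do not claim that $\beta_*$ is optimal.

As in \cite{GR,Ko} and in the work of Cheskidov and Luo \cite{CL}, our waves with different directions act at different times, and a Newton perturbation compensates for this. We choose the waves and the Newton perturbation together, by a finite iteration in the manner of K\"all\'en \cite{Ka}. This removes the low-frequency errors to arbitrary order and leads to part (a). Part (b) needs three further ingredients.

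First, solutions with $\alpha>1/3$ obey a local energy balance, so the errors must respect it too. We track an energy current and cancel it by cubic interactions, an idea taken from Isett \cite{Is2} and De Lellis and Kwon \cite{DK}.

Second, we switch each shear wave on and off by its own buoyancy. For a wave of unit amplitude and frequency $K$, this leaves an error $T\sim K^{-1}$ in the heat flux, while $|\na v|\sim K$. The temperature amplitude needed at the next step is $(|\na v||T|)^{1/2}\sim1$, so this device alone does not give a convergent scheme.

Third, we reduce $T$ without increasing $\na v$. We insert finer waves that are almost aligned with the shear. The shear turns them over and amplifies them transiently; this is the Orr mechanism \cite{Orr}. While they are large they carry heat across the shear, and we create and remove them while they are small.

Section \ref{s:pre} fixes the notation. Section \ref{s:ind} states two iterative propositions and deduces Theorem \ref{main}. The propositions are proved in Sections \ref{s:setup}--\ref{s:nash}. Appendix \ref{s:rigid} contains the proof of Theorem \ref{rigid}, which is independent of the constructions.

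\section{Preliminaries and Mathematical Framework}\label{s:pre}

We write $\xi^\perp=J\xi=(-\xi_2,\xi_1)$, $(\na v)_{ij}=\pa_jv_i$, $(\div A)_i=\pa_jA_{ij}$ and $A:B=A_{ij}B_{ij}$. The Leray projection is $\mathbb P$, and $\|\cdot\|$ is the supremum norm in space and time. For divergence-free $v$ let $D_v=\pa_t+v\cdot\na$. Then
\begin{equation}\label{ids}
D_v\div Y=\div(D_vY-Y\cdot\na v),\qquad \na^\perp\psi\cdot\na f=-\div(\psi\na^\perp f).
\end{equation}
In the constructions, all fields are bounded and measurable in time with values in every $C^n$. Those that are differentiated in time are Lipschitz in time.

\subsection{Orders of magnitude}
We work on $\T_\lambda=\R^2/(2\pi\lambda\Z)^2$ with a small parameter $h$, where
\[
\lambda,\ h^{-1}\in\N,\qquad \lambda\le h^{-1/\nu}
\]
and $\nu>0$ is fixed. Constants may depend on fixed parameters such as $\nu$, but not on $h$, $\lambda$ or the solution. We always take $h$ sufficiently small.

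Fields may also depend on an auxiliary real parameter $z$ and on an angle $\sigma$. We write $f=O(h^a)$ if, for every $n$, the derivatives of $f$ in $(x,z,\sigma)$ of order at most $n$ are bounded by $C_nh^a|\log h|^{C_n}$. No time derivatives are included.

A Calder\'on--Zygmund operator $\mathcal T$ will mean a Fourier multiplier whose symbol is smooth away from the origin and homogeneous of degree zero. A dyadic decomposition gives
\begin{equation}\label{CZ}
\|\mathcal Tf\|\lesssim\log(2\lambda\Lambda)\big(\|f\|+\Lambda^{-1}\|\na f\|\big),\qquad\Lambda\ge1.
\end{equation}
So these operators preserve the classes $O(h^a)$. Suppose that $\na v,\pa_zv=O(h^a)$ with $a>0$. By Gr\"onwall's inequality, on unit time intervals the flow of $v$ and its inverse have gradient $\I+O(h^a)$ and $z$-derivative $O(h^a)$. Composition with them also preserves the classes.

The parameter $z$ is used only through the next lemma.

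\begin{lem}\label{iter}
Let $a_1,\dots,a_r\ge0$, and let $\cE$ act on tuples of fields $G=(G_1,\dots,G_r)$. Suppose that, for every $z$-dependent tuple with $G_i=O(h^{a_i})$ for all $i$, we have
\[
\cE_i(G)=O(h^{a_i}),\qquad \pa_z\cE_i(G)=O(h^{a_i+1}).
\]
Then for every $M$ there is $G$ with $G_i=O(h^{a_i})$ and $\cE(G)-G=O(h^M)$.
\end{lem}

\begin{proof}
Put $G^0=0$ and $G^{j+1}=\cE(G^j)$. If $G_i^{j+1}-G_i^j=O(h^{a_i+j})$, apply the hypothesis to $G^j+zh^{-j}(G^{j+1}-G^j)$ and integrate over $0\le z\le h^j$. This gives the same bound with $j+1$ in place of $j$. Stop when $j\ge M$.
\end{proof}

\subsection{A div--curl estimate}

\begin{lem}\label{divcurl}
Let $f$ be a mean-zero vector field with $D_v\div f=\div G_1$ and $D_v\curl f=\div G_2$. Then $D_vf$ is a sum of Calder\'on--Zygmund operators applied to components of $G_1$, $G_2$ and $f\otimes\na v$.
\end{lem}

\begin{proof}
By \eqref{ids}, $\div D_vf=\div(G_1+f\cdot\na v)$ and $\curl D_vf=\div(G_2-f^\perp\cdot\na v)$. Moreover, $D_vf$ has mean zero.
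\end{proof}

\section{Induction Scheme}\label{s:ind}

We use the Euler--Boussinesq--Reynolds system with a gravity constant $g$:
\begin{equation}\label{EBR}
D_vv+\na p+\div R=g\theta e_2,\qquad \div v=0,\qquad D_v\theta+\div T=0.
\end{equation}
The matrix $R$ need not be symmetric. Our solutions have compact temporal support, and $v,\theta$ have zero spatial mean. A solution is \emph{compatible} if $g=1$ and
\begin{equation}\label{compat}
T_2=R:\na v+\pa_2\varphi
\end{equation}
for a scalar $\varphi$, the energy current. We then call $\cD=(R,T_1,\varphi)$ its \emph{data}.

When $g=1$, let $\ba$ be the mean-zero field with $\div\ba=-2\det\na v$ and $\curl\ba=\pa_1\theta$. Then
\begin{equation}\label{acc}
D_vv=\ba-\mathbb P\div R.
\end{equation}
In particular, if $\na v,\na\theta,R=O(1)$, then $\na\ba$, $\na D_vv$ and $D_v\na v=\na D_vv-(\na v)^2$ are $O(1)$.

\subsection{Main propositions}
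Let $K=h^{-N}$ with $N\in\N$. The basic inductive assumption, for a solution on $\T_\lambda$, is
\begin{equation}\label{H0}
\|\na^n(\na v,\na\theta,R,T)\|\le h^{40(n+1)},\qquad0\le n\le L.
\end{equation}
For compatible solutions we require the same bounds for $\varphi$, and also
\begin{gather}
\|D_v\ba\|\le K^{1/2},\label{H1}\\
\inf_{\deg\mathsf p\le m}\ \sup_{t\in I}|\dot X(t)-\mathsf p(t)|\le h^{40}.\label{H2}
\end{gather}
Here $X$ is any trajectory of $v$, $I$ is any interval of length one, and $\mathsf p$ ranges over polynomials.

In both propositions below, the temporal support of the new solution lies within distance one of the old support, and
\begin{equation}\label{close}
\|v^+-v\|\le1,\qquad\|\theta^+-\theta\|\le1.
\end{equation}

\begin{prop}\label{propA}
Let $N\ge10$ and $\nu>0$. There are $L$ and $h_*>0$ such that, for $h<h_*$ and $0<g\le1$, every solution of \eqref{EBR} satisfying \eqref{H0} admits a new solution with
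\[
\|\na^{n+1}(v^+,\theta^+)\|\le K^{n+1},\qquad\|\na^n(R^+,T^+)\|\le K^{n-1},\qquad0\le n\le L.
\]
\end{prop}

\begin{prop}\label{propB}
There are absolute integers $N,m$ with the following property. For every $\nu>0$ there are $L$ and $h_*>0$ such that, for $h<h_*$, every compatible solution satisfying \eqref{H0}--\eqref{H2} admits a new compatible solution with
\begin{equation}\label{outB}
\|\na^n(K^{-1}\na v^+,K^{-2}\na\theta^+)\|\le K^{2n},\qquad
\|\na^n(K^2R^+,KT^+,K^3\varphi^+)\|\le h^{300}K^{2n}
\end{equation}
for $0\le n\le L$. Moreover, $\|D_{v^+}\ba^+\|\le K^{3/2}$. On every time interval of length $h^{80}/K$, the acceleration of each trajectory of $v^+$ is within $h^{80}$ of a polynomial of degree less than $m$.
\end{prop}

\subsection{Proof of Theorem \ref{main}, assuming the propositions}
We first choose exponents $\alpha_0>\alpha$, $\beta_0>\beta$ and integers $N,N'$.

In case (a), take $\alpha_0\le\beta_0$ with $\alpha_0+2\beta_0<1$. This is possible because $\alpha<1/3$. Then take $N,N'$ with
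\begin{equation}\label{NN}
N'(\alpha_0+\beta_0)+50\le N\le N'(1-\beta_0)-50.
\end{equation}
In case (b), take $N$ from Proposition \ref{propB} and set
\[
N'=2N+161,\qquad\beta_0=\frac1{N'},\qquad\alpha_0=\frac{1+\beta_0}2,\qquad\varepsilon_0=\frac{\beta_0}4.
\]
In both cases choose an integer $1/\nu\ge\max(200,8N')$ so large that $\alpha(1+2N\nu)<\alpha_0$ and $\beta(1+2N\nu)<\beta_0$. For a large integer $1/h_0$ define
\[
\lambda_0=h_0^{-1/\nu},\qquad h_q=\lceil\lambda_q^\nu\rceil^{-1},\qquad\lambda_{q+1}=\lambda_qh_q^{-N'}.
\]
Then $h_q^{5/4}\le h_{q+1}\le h_q$.

Given a solution of \eqref{EBR} on $\T^2$ with $g=1$, we express it \emph{in the units of level $q$} by writing
\[
(v,\theta,p,R,T,\varphi)(x,t)=(V\hat v,\Theta\hat\theta,V^2\hat p,V^2\hat R,V\Theta\hat T,V^3\hat\varphi)(\lambda_qx,\lambda_qVt),
\quad V=\lambda_q^{-\alpha_0},\quad\Theta=\lambda_q^{-\beta_0}.
\]
The rescaled fields solve \eqref{EBR} on $\T_{\lambda_q}$ with $g=\lambda_q^{2\alpha_0-\beta_0-1}$. In case (a), $g\le\lambda_q^{-2/3}$. In case (b), $g=1$ and \eqref{compat} is preserved.

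\smallskip\noindent\emph{The inductive step.}
Suppose that the $q$-th solution satisfies the inductive assumptions in the units of level $q$, with $h=h_q$. Apply the relevant proposition and pass to the units of level $q+1$.

In case (a), \eqref{NN} bounds the left side of \eqref{H0} by $h^{50(n+1)}\le h_{q+1}^{40(n+1)}$.

In case (b), the units of velocity, temperature, length and time are multiplied by $h^{81}/K$, $h$, $h^{161}/K^2$ and $h^{80}/K$. So $\na v,\na\theta,R,T,\varphi$ are now bounded by $h^{80},h^{160},h^{138},h^{218},h^{57}$ respectively, and each further derivative gains $h^{161}$. This gives \eqref{H0}. The unit of acceleration is multiplied by $h$. Hence the left side of \eqref{H1} is at most $h^{79}K^{1/2}$. After one integration in time, the left side of \eqref{H2} is at most $h^{79}$. Thus all the assumptions propagate.

\smallskip\noindent\emph{The initial solution.}
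We use the units of level $0$. Let $h=h_0$ and $\mu=h^{-42}$, and fix $\chi\in C_c^\infty(\R)$ with $\chi(0)=1$. In case (a), take a hydrostatic pressure and
\[
\theta_0=h^{-1}\chi(t/\mu^2)\cos(x_2/\mu),\quad v_0=\theta_0e_1,\quad
T_0=-h^{41}\chi'(t/\mu^2)\sin(x_2/\mu)e_2,\quad R_0=e_1\otimes T_0.
\]
In case (b), let $p_0,R_0,\varphi_0$ vanish and take
\[
v_0=h^{-1}\chi(t/\mu)\cos(x_1/\mu)e_2,\quad\theta_0=h^{41}\chi'(t/\mu)\cos(x_1/\mu),\quad
T_0=-h^{41}\chi''(t/\mu)\sin(x_1/\mu)e_1.
\]
Both satisfy \eqref{EBR} and \eqref{H0}. The second is compatible. It has $D_{v_0}v_0=\ba=\theta_0e_2$ and $\|D_{v_0}\ba\|\lesssim h^{83}$, which gives \eqref{H1} and \eqref{H2}.

\smallskip\noindent\emph{The limit.}
In the original units,
\[
\|v_{q+1}-v_q\|\le\lambda_q^{-\alpha_0},\qquad\|\na(v_{q+1}-v_q)\|\lesssim\lambda_q^{1+2N\nu-\alpha_0},
\]
and the same holds for $\theta_q$ with $\beta_0$ in place of $\alpha_0$. By interpolation, $(v_q,\theta_q)$ converges in $C_tC_x^\alpha\times C_tC_x^\beta$. Since $R_q,T_q\to0$ uniformly, the limit $(v,\theta)$ is a weak solution. Its temporal support is compact because $\sum_q\lambda_q^{\alpha_0-1}<\infty$.

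For the time regularity we may assume $\alpha,\beta>0$. Mollifying \eqref{EB} in space at scale $\ell$, and using the commutator estimate \eqref{CET} below, gives $\|\pa_tv_\ell\|\lesssim\ell^{\alpha-1}$ and $\|\pa_t\theta_\ell\|\lesssim\ell^{\beta-1}$. The choice $\ell=|t-t'|$ yields the H\"older bounds in time.

In the units of level $0$, the fields $v,\theta$ are within distance $2$ of $v_0,\theta_0$. Hence $v\ne0$. In case (a), also $\theta\ne0$, so \eqref{norms} fails. The spatial mean of $|v|^2$ grows from $0$ to at least $h^{-2}/4$, whereas the time integral of the mean of $g|\theta v_2|$ is at most $Cg\mu^2h^{-1}\le1$. So \eqref{energy} fails too. In case (b), \eqref{energy} holds because $\alpha>1/3$. Together with $v\neq0$ it forces $\theta\ne0$, and so \eqref{norms} fails.\qed

\section{Set up for the Newton Step}\label{s:setup}

We call a term \emph{negligible} if it is $O(h^M)$, where $M$ can be made arbitrarily large by increasing $L$ and the lengths of the finite iterations below. For oscillating terms, each spatial derivative may cost a factor $K$ in Proposition \ref{propA} and $K^2$ in Proposition \ref{propB}. We fix $M$ after $N$ and $\nu$, so large that $h^M$ absorbs the fixed powers of $K$ and $\lambda$ that multiply such terms. We then fix $L$, and finally $h_*$.

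\begin{lem}\label{absorb}
Suppose that $v$ is divergence-free with mean zero, that $\theta$ has negligible mean, and that \eqref{EBR} holds up to negligible residuals. Then a negligible change of $R,T$ and of the mean of $\theta$ gives an exact solution. If \eqref{compat} holds, it can be preserved by a negligible change of $\varphi$.
\end{lem}

\begin{proof}
Subtract the mean from $\theta$. Its time derivative is the mean of the temperature residual, so the residuals $r_1,r_2$ of the two equations remain negligible. They now have mean zero. Subtract $\na\Delta^{-1}r_1$ from $R$. In the compatible case, adjust $T_2$ according to \eqref{compat} and include the change in $r_2$. Finally, subtract $\na\Delta^{-1}r_2$ from $T$ and $\Delta^{-1}r_2$ from $\varphi$. These operators commute with derivatives and have norm $\lesssim\lambda^2$ on $L^\infty$.
\end{proof}

Fix a kernel $\varrho$ whose Fourier transform lies in $C_c^\infty$ and equals one near the origin. Replace $v,p,\theta,R,T$ by their spatial convolutions with $\varrho$. In the compatible case, also convolve $\varphi$ and define $T_2$ by \eqref{compat}.

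We have $\|f-f*\varrho\|\lesssim\|\na^Lf\|$ and $\|(v,\theta)\|\lesssim\lambda$. By \eqref{H0}, the commutators of the convolution with the products $v\otimes v$, $v\theta$ and $R:\na v$ are therefore $\lesssim\lambda h^{40L}$. They have bounded spectrum, so they are negligible. After Lemma \ref{absorb} we may thus assume that
\begin{equation}\label{smooth}
\na v,\ \na\theta,\ R,\ T,\ \varphi=O(h^{40}).
\end{equation}

The fields have changed by at most $h^M$ in $C^5$. By \eqref{EBR}, $D_v\ba$ is obtained from $(v,\theta,R,T)$ by products, $\Delta^{-1}$ and a few spatial derivatives. Hence \eqref{H1} persists with an extra factor $2$. So does \eqref{H2}, by Gr\"onwall's inequality.

We treat separately each interval $[i,i+1]$, $i\in\Z$, that meets the temporal support. Our perturbations of $v$ and $\theta$ will vanish at its endpoints, so it suffices to consider $[0,1]$. Let $X(y,t)$ be the flow of $v$ with $X(y,0)=y$. We identify functions of $(y,t)$ with functions of $(x,t)$ through $x=X(y,t)$. Then $D_v$ is the time derivative at fixed $y$, and $\na_yX=\I+O(h^{40})$. We abbreviate $\int_0^1G(y,t)\,dt$ to $\int G$.

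\section{Newton Perturbations}\label{s:newton}

Let a matrix field $\sN$ and a vector field $Y$ be given. Decompose
\[
\sN=(D_v\psi)J+\pi\I+B_0,\qquad\div_yB_0=0,
\]
where $\psi(\cdot,0)=0$ and
\[
D_v\psi=\Delta_y^{-1}\curl_y\div_y\sN,\qquad
\pi=\Delta_y^{-1}\div_y\div_y\sN+\frac12\fint_{\T_\lambda}\operatorname{tr}\sN.
\]
The field $B=B_0(\na_yX)^T$ satisfies $\div_xB=0$ by Piola's identity. Define
\[
u=\na^\perp\psi,\qquad v'=v+u,\qquad\theta'=\theta+\div Y,\qquad p'=p+\pi.
\]
With $S_{ij}=\pa_i^\perp v_j+\pa_j^\perp v_i$, the identities \eqref{ids} give
\begin{equation}\label{accdiff}
D_{v'}v'-D_vv=\div\big((D_v\psi)J-\psi S+u\otimes u\big).
\end{equation}
It follows that $(v',p',\theta')$ solves \eqref{EBR} with
\begin{equation}\label{newerr}
\begin{aligned}
R'&=R-\sN+(B_0-B)+\psi S-u\otimes u+g\,e_2\otimes Y,\\
T'&=T-D_vY+Y\cdot\na v+\psi\na^\perp\theta-u\div Y.
\end{aligned}
\end{equation}

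In the compatible case $Y_2$ cannot be chosen freely. Let $\mathsf p(y,\cdot)$ be the $L^2(0,1)$ projection of $v(X(y,\cdot),\cdot)$ onto the polynomials of degree at most $m$. By \eqref{H2} and \eqref{smooth},
\begin{equation}\label{poly}
v-\mathsf p=O(h^{40}),\qquad\na\mathsf p=O(h^{40}).
\end{equation}

\begin{lem}\label{newton}
Let the given solution be compatible, let $Z$ be a scalar field, and set
\begin{equation}\label{Y2}
Y_2=\psi\curl v-\tfrac12|u|^2+\pa_2Z+\int_0^tB_0:\na_y\mathsf p\,dt'.
\end{equation}
Then $(v',p',\theta')$ is a compatible solution with data $\cD'=(R',\,T_1'+\pa_2\Phi_1,\,\Phi_2)$, where
\begin{equation}\label{Phi}
\Phi=(\varphi-D_vZ)e_2+Z\pa_2v+B^T(v-\mathsf p)-\psi J\div R-(\tfrac12|u|^2+\pi)u-(R')^Tu.
\end{equation}
Suppose also that $Y_1,Z$ vanish at $t=0,1$, and that $\int t^j\sN$ is a constant multiple of $\I$ for $0\le j\le m$. Then $u$ and $Y$ vanish at $t=0,1$.
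\end{lem}

\begin{proof}
Write $\omega=\curl v$. We have $J:\na v=\omega$. Since $(\na v)^2$ is a multiple of $\I$, we also have $S:\na v=0$. Using \eqref{newerr} and $D_v\omega=\pa_1\theta-\curl\div R$, we find
\[
T_2'-R':\na v=\pa_2\varphi-D_v(Y_2-\psi\omega)+\psi\curl\div R+B:\na v+u\otimes u:\na v-u_2\div Y.
\]
Here $\psi\curl\div R=-\div(\psi J\div R)-u\cdot\div R$. The difference of the two momentum equations, multiplied by $u$, gives
\[
u\otimes u:\na v-u_2\div Y=-\tfrac12D_v|u|^2-\div\big((\tfrac12|u|^2+\pi)u\big)+u\cdot\div(R-R').
\]
Insert these two identities and \eqref{Y2}, and subtract $R':\na u$. Since $B_0:\na_y\mathsf p=B:\na\mathsf p$ and $\div B=0$, the result is $T_2'-R':\na v'=\div\Phi$. Moving $\pa_2\pa_1\Phi_1$ into the horizontal flux proves the first assertion.

The moment conditions imply $\int D_v\psi=0$ and $\int t^jB_0=0$ for $j\le m$. Hence $\psi$ and the integral in \eqref{Y2} vanish at $t=1$.
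\end{proof}

\section{Nash Perturbations}\label{s:nash}

In this section $D=D_{v'}$, and $\Psi$ is the inverse flow of $v'$ with $\Psi(x,0)=x$.

\subsection{Pulses}
A \emph{pulse} consists of an integer $\kappa$, functions $\rho>0$ and $c$ on $\T_\lambda$, and a time profile $\chi$. The profile is independent of $h$, is the fourth power of a function in $C_c^\infty(0,1)$, and has $\int\chi^2=1$. Different pulses will have profiles with disjoint supports, so they do not interact.

In the following formulas $\rho$ and $c$ are composed with $\Psi$. Put
\[
\phi=\Psi_1-\kappa\Psi_2,\qquad b=\na^\perp\phi,\qquad b^0=(\kappa,1),\qquad
w=\chi\sqrt{2\rho}\,(\cos\sigma+c\cos2\sigma).
\]
Then $D\phi=0$, $Db=b\cdot\na v'$ and $\pa_1\phi=b_2$.

We treat $\sigma$ as an independent angle and substitute $\sigma=K\phi$ at the end. Accordingly $\na=\na_x+K\na\phi\,\pa_\sigma$, and $D$ acts at fixed $\sigma$. Let $\av f$ be the angular average of $f$ and $\{f\}=f-\av f$ its fluctuation. Averaging commutes with $\na$ and $D$. Fields without angular dependence are called \emph{slow}.

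Let $H=\pa_\sigma^{-1}w$ be the mean-zero primitive of $w$. The shear wave of the pulse is
\[
W^{(1)}=K^{-1}\na^\perp H=wb+K^{-1}\na_x^\perp H.
\]
It does not differentiate its own phase at the fast rate:
\begin{equation}\label{L}
W^{(1)}\cdot\na=\cL+K^{-1}\na_x^\perp H\cdot\na_x,\qquad\cL=wb\cdot\na_x-(b\cdot\na_xH)\pa_\sigma.
\end{equation}
If $\av f=0$ and $I_0=(Kb_2)^{-1}\pa_\sigma^{-1}$, then a telescoping sum gives
\begin{equation}\label{inv1}
f=\pa_1\sum_{l<l_0}I_0(-\pa_{x_1}I_0)^lf+(-\pa_{x_1}I_0)^{l_0}f.
\end{equation}
For large $l_0$ the last term is negligible. So we can invert $\pa_1$ on fluctuations with a gain of $K^{-1}$.

Let $W,\Xi,P$ have zero average, with $\div W=0$, and let $\bar\theta$ be slow. Insert $(v'+W,\,p'+P,\,\bar\theta+\Xi)$ into the equations without errors. The two residuals have averages
\begin{equation}\label{means}
Dv'+\na p'+\div\av{W\otimes W}-g\bar\theta e_2,\qquad D\bar\theta+\div\av{W\Xi},
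\end{equation}
and fluctuations
\begin{equation}\label{fluct}
r_v=\{DW+W\cdot\na(v'+W)+\na P-g\Xi e_2\},\qquad r_\theta=\{D\Xi+W\cdot\na(\bar\theta+\Xi)\}.
\end{equation}

\subsection{Proof of Proposition \ref{propA}}
We use three pulses with $c=0$ and $\kappa_i=0,2,-2$. The matrices $b_i^0\otimes b_i^0$ form a basis of the symmetric matrices. Their combination with weights $6,1,1$ is $8\I$.

Let $G=(G_R,G_T)$ consist of a matrix field $O(h^3)$ and a vector field $O(h^4)$. In the variables $y$, put
\[
f=\Delta^{-2}\curl\div\textstyle\int G_R,\qquad\Sigma=\na\na^\perp f+(\na\na^\perp f)^T.
\]
Then $\Sigma=O(h^3)$ is symmetric and $\curl\div\Sigma=\curl\div\int G_R$. Determine $\rho_i$, and choose $d_i$ linearly in $\int G_T$, so that
\[
\sum_i\rho_i\,b_i^0\otimes b_i^0=h^2\I+\Sigma,\qquad\sum_id_ib_i^0=\int G_T.
\]
Each $\rho_i$ is comparable to $h^2$. Apply Section \ref{s:newton} with
\[
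\sN=G_R-\sum_i\chi_i^2\rho_i\,b_i^0\otimes b_i^0,\qquad D_vY=G_T-\sum_i\chi_i^2d_ib_i^0,\qquad Y(\cdot,0)=0.
\]
Then $\psi=O(h^2)$ and $Y=O(h^4)$, and both vanish at $t=0,1$.

Take $\bar\theta=\theta'$ and $P=0$. On the $i$-th pulse take $W=W^{(1)}$ and $\Xi=\chi_i\,(d_i\sqrt{2/\rho_i})(\Psi)\cos\sigma$. Since $b=b^0+O(h^2)$ and $\Psi=y+O(h^2)$, formula \eqref{newerr} gives
\[
\cE(G):=G+\big(R'-\av{W\otimes W},\,T'-\av{W\Xi}\big)=\big(O(h^4),O(h^5)\big).
\]
By Lemma \ref{iter}, we can choose $G$ so that the averages \eqref{means} are negligible.

By \eqref{L}, the fluctuations \eqref{fluct} are $O(h)$. By \eqref{inv1}, they are divergences of fields $O(hK^{-1})$ up to negligible terms, and the spatial mean of $\Xi$ is negligible. The perturbations of $v$ and $\theta$ are $O(h)$. Substituting $\sigma=K\phi$ and applying Lemma \ref{absorb} completes the proof.\qed

\subsection{Buoyancy-driven pulses and Orr waves}
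From now on $g=1$. For a pulse define
\[
A(b)=b\otimes b+\frac{|b|^2}{2b_2}\,e_2\otimes b,\qquad\mathsf j=\tfrac12|b|^2\av{w^3}\,b.
\]
Note that $\av{w^2}=\chi^2\rho(1+c^2)$ and $\av{w^3}=\frac34c\chi^3(2\rho)^{3/2}$.

\begin{lem}\label{orr}
Let $N$ be larger than an absolute constant. Let $(v',p',\theta')$ be a compatible solution on $[0,1]$ with $\na v',\pa_zv'=O(h^{18})$ and $\na\theta',\cD'=O(1)$. Consider finitely many pulses, each satisfying
\[
|\kappa|\le h^{-4},\qquad c=O(h^3),\qquad\rho_0\le\rho=O(\rho_0),\qquad h^{33}\le\rho_0\le h^{17}\max(1,|\kappa|)^{-4}
\]
for some constant $\rho_0$. There are slow data $\tilde\cD=(\tilde R,\tilde T_1,\tilde\varphi)$, determined by $v',\theta'$ and the pulses, such that
\begin{equation}\label{effective}
\tilde\cD=\sum_{\rm pulses}\Big(\av{w^2}A(b),\ \ \frac{b_1}{b_2}\big(\av{w^2}A(b):\na v'+\div\mathsf j\big)+\pa_2\mathsf j_1,\ \ \mathsf j_2\Big)+O(K^{-1/2}).
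\end{equation}
If $\cD'-\tilde\cD$ is negligible, then there are perturbations of $v',\theta'$, bounded by $h$ and supported in $0<t<1$, which give a compatible solution up to negligible residuals. After Lemma \ref{absorb}, this solution satisfies \eqref{outB}.
\end{lem}

\begin{proof}
It suffices to treat one pulse. Set
\[
\delta=h^{301},\qquad\tau_0=h^{-4N_1},\qquad k=K^2\tau_0^{-7/4}.
\]
The symbol $C_*$ denotes a factor $h^{-C}$ with $C$ absolute, in particular independent of $N_1$ and $N$. We fix the integer $N_1$ so that $C_*\tau_0^{-1/4}\le\delta$ for the finitely many such factors below.

There will be a second angle $\zeta$. We write $f=\cO(K^a)$ if
\begin{equation}\label{calO}
|\pa_{x,z,\zeta}^n\pa_\sigma^jf|\le C_{n,j}K^ah^{-N_*(1+j)}|\log h|^{C_{n,j}}\qquad\text{for all }n,j,
\end{equation}
where $N_*$ depends only on $N_1$. We take $N$ much larger than all the exponents $N_*$ that occur. It is important that $N_*$ does not depend on $n$: a slow field that is $\cO(K^{-1})$ is then $O(K^{-1/2})$.

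\smallskip\noindent\emph{Step 1: the shear wave.}
We have $b=b^0+O(h^{18}|b^0|)$, so $b_2=1+O(h^{14})$. Also $|b|^2w=O(h^8)$. Put
\begin{equation}\label{r0}
r^0=D(wb)+wb\cdot\na v'+\cL(wb),\qquad\Xi^{(1)}=\frac{b\cdot\{r^0\}}{b_2},\qquad U^0=\frac{|b|^2\av{w^2}}{2b_2}\,b.
\end{equation}
The vector $\{r^0\}-\Xi^{(1)}e_2$ is orthogonal to $b$, and hence parallel to $\na\phi$. A pressure of size $\cO(K^{-1})$ removes it. Thus $(W^{(1)},\Xi^{(1)})$ has $r_v=\cO(K^{-1})$.

In Step 5 we shall take $\bar\theta=\theta'-\div U$ with $U=U^0+\cO(K^{-1})$. Then $r_\theta=\pa_\sigma F+\cO(K^{-1})$, where
\[
F=\pa_\sigma^{-1}\big\{D\Xi^{(1)}+\cL\Xi^{(1)}+wb\cdot\na(\theta'-\div U^0)\big\}.
\]
Since $D\na v'=O(1)$ by \eqref{acc}, we have $F=O(h^8)$.

The function $w$ is even in $\sigma$, and $\cL$ preserves evenness. So $F$ is odd, and it vanishes at the zeros of $\sin\sigma$. Every term of $F$ contains a factor $\chi$, $\chi'$ or $\chi''$, and these are $\lesssim\chi^{1/2}$. Therefore
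\begin{equation}\label{Fsmall}
|F|\le\min\big(|\sin\sigma|,\chi^{1/2}\big).
\end{equation}
Thus the error is small wherever the shear degenerates.

\smallskip\noindent\emph{Step 2: the Orr waves.}
Divide time into intervals of length $2\tau_0/K$. Consider one of them, with midpoint $t_*$, and put $\tau=K(t-t_*)\in[-\tau_0,\tau_0]$. Let $[f]$ be the average of $f$ over this interval along the trajectories of $v'$, with $\sigma$ fixed. Thus $D[f]=0$.

Let $\phi'(x,t,\sigma)$ solve
\[
(D+W^{(1)}\cdot\na)\phi'=0,\qquad\phi'(x,t_*,\sigma)=b^0\cdot x,
\]
and put $\xi=\na\phi'$. By \eqref{L}, this is a transport equation in $(x,\sigma)$ whose vector field has derivatives $O(h^8)$. Differentiating it in $x$ and $\sigma$ gives
\[
\na_x\phi'=b^0+\cO(K^{-1}),\qquad\pa_\sigma\phi'=-(t-t_*)s+\cO(K^{-2}),\qquad s:=(b\cdot b^0)\,\pa_\sigma w.
\]
Define $\xi^0=b^0-\tau s\na\phi$, and let $\pa_\tau$ act only on the explicit variable $\tau$. Then
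\begin{equation}\label{xi}
\xi=\xi^0+\cO(K^{-1}),\qquad
(D+W^{(1)}\cdot\na)\xi^\perp=\xi^\perp\cdot\na(v'+W^{(1)})=K\pa_\tau\xi^{0\perp}+\cO(1).
\end{equation}
We shall substitute $\zeta=k\phi'$. So $\na$ acquires the term $k\xi\pa_\zeta$, and $D$ acquires $k(D\phi')\pa_\zeta$. The average $\av\cdot$ is now taken over both angles, and it still commutes with $\na$ and $D$.

Let $0\le\eta_0\le1$ be smooth, zero on $[0,\frac12]$ and one on $[1,\infty)$. Put
\[
\eta=\eta_0(|\sin\sigma|/\delta)\,\eta_0(\chi(t_*)/\delta^2).
\]
Since $\pa_\sigma w=-\chi\sqrt{2\rho}\,\sin\sigma\,(1+4c\cos\sigma)$, we have $C_*^{-1}\le|s|\le1$ on the support of $\eta$. The vectors $b^0$ and $\na\phi$ are almost orthogonal and have almost equal length. Hence, on that support,
\begin{equation}\label{xibounds}
|\xi^0|\sim|b^0|(1+|\tau s|),\qquad\text{and}\qquad|\xi_1^0|=|\kappa-\tau sb_2|\sim\tau_0|s|\quad\text{if }|\tau|\ge\tau_0/2.
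\end{equation}
Fix $\gamma\in C_c^\infty(-\frac34,\frac34)$ equal to one on $[-\frac12,\frac12]$, and define
\[
\Omega=\eta\,\gamma(\tau/\tau_0)\,\tau_0^{-1/2}\Big(\frac4\pi\,\tau_0^2|s|[F]+\kappa\tau-\frac12sb_2\tau^2\Big),\qquad
\Upsilon=\frac{\pa_\tau\Omega}{\xi_1^0}.
\]
In this step $\pi$ is the usual number. The quotient is smooth, because $\Upsilon=\eta\tau_0^{-1/2}$ for $|\tau|\le\tau_0/2$. By \eqref{xibounds},
\begin{equation}\label{amps}
|\Omega|\le C_*\tau_0^{3/2},\qquad|\Upsilon|\le C_*\tau_0^{-1/2},\qquad
|\pa_\tau\Upsilon/\xi_1^0|\le C_*\tau_0^{-5/2},\qquad k|\xi|\le\delta K^2.
\end{equation}

Up to logarithms, every $(x,z)$-derivative of $s$ is $\lesssim|s|$. So the corresponding derivatives of $\xi^0$ are $\lesssim|\xi^0|$, and those of $\xi_1^0$ are $\lesssim|\xi_1^0|$ for $|\tau|\ge\tau_0/2$. Division by $|\xi^0|^2$ or $|\xi|^2$, and by $\xi_1^0$ in this range, therefore respects the uniformity in $n$ required in \eqref{calO}.

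The Orr wave is
\[
W^{(2)}=\frac1{Kk}\na^\perp\Big(\frac{\Omega\sin\zeta}{|\xi^0|^2}\Big)
=\frac{\Omega\,\xi^\perp\cos\zeta}{K|\xi^0|^2}+\cO(K^{-2}),\qquad\Xi^{(2)}=\Upsilon\cos\zeta.
\]
It vanishes near the ends of the short interval. We have $W^{(2)}=\cO(K^{-1})$ and $kW^{(2)}\cdot\xi=\cO(1)$, so $W^{(2)}\cdot\na$ preserves each class $\cO(K^a)$. By \eqref{xi},
\begin{equation}\label{orracc}
\begin{gathered}
(D+W^{(1)}\cdot\na)W^{(2)}+W^{(2)}\cdot\na W^{(1)}=\mathsf a\cos\zeta+\cO(K^{-1}),\\
\mathsf a=\pa_\tau\Big(\frac{\Omega\,\xi^{0\perp}}{|\xi^0|^2}\Big)+\frac{\Omega\,\pa_\tau\xi^{0\perp}}{|\xi^0|^2}.
\end{gathered}
\end{equation}
Now $\xi^{0\perp}\cdot(\mathsf a-\Upsilon e_2)=\pa_\tau\Omega-\xi_1^0\Upsilon=0$. Hence a pressure of size $\cO(K^{-2})$ removes $(\mathsf a-\Upsilon e_2)\cos\zeta$, and $r_v$ remains $\cO(K^{-1})$.

Since $\xi^{0\perp}\cdot\na\phi=-b\cdot b^0$, the average in $\zeta$ of $\div(W^{(2)}\Xi^{(2)})$ equals
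\[
-\pa_\sigma Q+\cO(K^{-1}),\qquad Q=\frac{(b\cdot b^0)\,\Omega\Upsilon}{2|\xi^0|^2}.
\]
We compute $[Q]$. Freezing all arguments except $\tau$ costs $\cO(K^{-1})$. For $|\tau|\le\tau_0/2$, the product $\Omega\Upsilon$ differs from $\frac4\pi\eta^2\tau_0|s|[F]$ by at most $C_*\eta^2(1+\tau^2)/\tau_0$. For $|\tau|\ge\tau_0/2$, we have $|Q|\le C_*/\tau_0$. Finally,
\[
\int_\R\frac{d\tau}{|b^0-\tau s\na\phi|^2}=\frac{\pi}{|s|\,b\cdot b^0},
\]
and the range $|\tau|\ge\tau_0/2$ contributes at most $C_*/\tau_0$ to this integral. It follows that $|[Q]-\eta^2[F]|\le C_*/\tau_0$. Together with \eqref{Fsmall}, this gives the gain on which the scheme rests:
\begin{equation}\label{E}
E:=[F-Q]\qquad\text{satisfies}\qquad|E|\le3\delta.
\end{equation}

\smallskip\noindent\emph{Step 3: correctors.}
We split each fluctuation into its \emph{$\sigma$-part}, which is its average in $\zeta$, and the remaining \emph{$\zeta$-part}.

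On each short interval let $\Xi^{(3)}$ solve $D\Xi^{(3)}=-\pa_\sigma(F-Q-E)$, starting from zero. It returns to zero at the end of the interval, and it is $\cO(K^{-1})$. After we add it, the $\sigma$-part of $r_\theta$ is $\pa_\sigma E+\cO(K^{-1})$.

The $\sigma$-part of $r_v$ now has the form $K^{-1}(f_1b+f_2\na\phi)$ with $f_1,f_2=\cO(1)$. Mollify $f_1$ along the trajectories of $v'$, at time scale $K^{-1/2}$ and with a compactly supported kernel. This gives
\[
f_1=f^\flat+Df^\sharp,\qquad f^\flat=\cO(1),\quad Df^\flat=\cO(K^{1/2}),\quad f^\sharp=\cO(K^{-1/2}).
\]
The temporal supports grow by at most $K^{-1/2}$, so different pulses remain disjoint. Add
\[
W^{(3)}=-K^{-2}\na^\perp\pa_\sigma^{-1}f^\sharp,\qquad\Xi^{(4)}=K^{-1}|b|^2f^\flat/b_2,
\]
and a pressure $\cO(K^{-2})$ that removes the multiples of $\na\phi$. These cancel $K^{-1}(f_1b+f_2\na\phi)$ up to $\cO(K^{-3/2})$.

We have $W^{(3)}=\cO(K^{-3/2})$ and $W^{(3)}\cdot\na\phi=\cO(K^{-5/2})$. So $W^{(3)}\cdot\na$ multiplies orders by $K^{-3/2}$ on functions independent of $\zeta$, and by at most $K^{1/2}$ in general. Also $D\Xi^{(4)}=\cO(K^{-1/2})$.

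Let $W,\Xi,P$ be the sums of all the terms introduced so far. The estimates above give
\begin{equation}\label{table}
\begin{array}{c|cc}
&\sigma\text{-part}&\zeta\text{-part}\\ \hline
r_v&\cO(K^{-3/2})&\cO(K^{-1/2})\\
r_\theta&\pa_\sigma E+\cO(K^{-1/2})&K\pa_\tau\Upsilon\cos\zeta+\cO(K^{1/2})
\end{array}
\end{equation}

\smallskip\noindent\emph{Step 4: the new errors.}
On $\sigma$-parts we invert $\pa_1$ by \eqref{inv1}. On $\zeta$-parts we invert $\Delta$ by the analogous series, starting from $(k|\xi|)^{-2}\pa_\zeta^{-2}$. Indeed, $\Delta-k^2|\xi|^2\pa_\zeta^2$ raises orders by at most $K^3$, so each term of the series gains a factor $K^{-1}h^{-CN_*}$. Up to negligible terms, $\Delta$ thus has a right inverse that lowers orders by $K^4$.

By \eqref{table}, there is $R^+=\cO(K^{-5/2})$ of zero average with $r_v+\div R^+$ negligible. Since $\na W=\cO(K)$, we have $R^+:\na(v'+W)=\cO(K^{-3/2})$. Adding $\pa_2\{R^+:\na(v'+W)\}$ to $r_\theta$ therefore leaves the second row of \eqref{table} unchanged.

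We write the $\sigma$-part of this sum, and the leading term of its $\zeta$-part, as $\pa_1$-derivatives. We write the rest as $(\pa_1^2+\pa_2^2)$ of a function. In this way
\[
r_\theta+\pa_1T_1^++\pa_2\{R^+:\na(v'+W)\}+\pa_2^2\varphi^+
\]
becomes negligible, with fields of zero average satisfying
\begin{equation}\label{Tplus}
T_1^+=-\frac{\{E\}}{Kb_2}-\frac{K\pa_\tau\Upsilon}{k\,\xi_1^0}\sin\zeta+\cO(K^{-3/2}),\qquad\varphi^+=\cO(K^{-7/2}).
\end{equation}
The component $T_2^+$ defined by \eqref{compat} is $\cO(K^{-3/2})$.

By \eqref{E} and \eqref{amps}, the two explicit terms in \eqref{Tplus} are at most $7\delta/K$ and $C_*\tau_0^{-3/4}/K$. Moreover,
\[
|\na W^{(1)}|\le h^7K,\qquad|\na W^{(2)}|\le C_*\tau_0^{-1/4}K\le\delta K,\qquad|W|+|\Xi|\le h^7.
\]
After substitution of the angles, a further derivative costs at most $k|\xi|\le\delta K^2$ if it falls on $\zeta$. Otherwise it costs $Kh^{-N_*}$, which leaves a spare power of $K$. These bounds give \eqref{outB}.

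\smallskip\noindent\emph{Step 5: the averaged equations.}
Set $U=(U_1^0,\frac12\av{|W|^2})$, so that $U=U^0+\cO(K^{-1})=O(h^{17})$, and set $\bar\theta=\theta'-\div U$. This is not circular, since $W,\Xi,P$ were defined using only $U^0$.

Multiply $r_v+\div R^+$ by $W$ and average. Up to a negligible term, this gives
\begin{equation}\label{TKE}
\av{W_2\Xi}+\av{R^+:\na W}=DU_2+\av{W\otimes W}:\na v'+\div\tilde\Phi,
\end{equation}
where $\tilde\Phi=\av{(\frac12|W|^2+P)W+(R^+)^TW}$. Define
\[
\tilde R=\av{W\otimes W}+e_2\otimes U,\qquad
\tilde T_1=\av{W_1\Xi}-DU_1+U\cdot\na v_1'+\pa_2\tilde\Phi_1,\qquad\tilde\varphi=\tilde\Phi_2.
\]
Consider the compatible system for $(v'+W,\,p'+P,\,\bar\theta+\Xi)$ with data $(R^+,T_1^+,\varphi^+)$. By Step 4, its fluctuating residuals are negligible. By \eqref{means}, \eqref{ids} and \eqref{TKE}, its averaged residuals are, up to negligible terms,
\[
Dv'+\na p'+\div\tilde R-\theta'e_2,\qquad D\theta'+\pa_1\tilde T_1+\pa_2(\tilde R:\na v')+\pa_2^2\tilde\varphi.
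\]
These are negligible if $\cD'-\tilde\cD$ is. The spatial mean of $\Xi$ is negligible by the inversions of Step 4, so Lemma \ref{absorb} applies.

It remains to prove \eqref{effective}. Up to $\cO(K^{-1})$, we have $\tilde R=\av{w^2}A(b)$ and $\tilde\Phi=\mathsf j$. To the same accuracy, $\tilde T_1-\pa_2\tilde\Phi_1$ is the first component of
\[
\av{w\Xi^{(1)}}\,b-DU^0+U^0\cdot\na v'.
\]
This vector is parallel to $b$, because $Db=b\cdot\na v'$. By \eqref{r0} and the identity $\av{\cL f}=\div(\av{wf}b)$, its second component is $\av{w^2}A(b):\na v'+\div\mathsf j$. This proves \eqref{effective}.
\end{proof}

\subsection{Choice of the pulses}
We now begin the proof of Proposition \ref{propB} by making $\cD'-\tilde\cD$ negligible. The integer $m$ will be fixed in Section \ref{s:verify}. Put
\[
A_\kappa=A((\kappa,1))=\begin{pmatrix}\kappa^2&\kappa\\ \frac12\kappa(\kappa^2+3)&\frac12(\kappa^2+3)\end{pmatrix}.
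\]
The matrices $A_{\pm1},A_{\pm2}$ form a basis of $\R^{2\times2}$, and $A_1+A_{-1}+2A_2+2A_{-2}=18\I$.

Gaussian quadrature on $[0,1]$ with $m+1$ nodes has positive weights. Near each node place four narrow, disjoint profiles $\chi_i$, one for each $\kappa_i\in\{\pm1,\pm2\}$. If they are close enough to the nodes, then by continuity the linear map
\[
\mathcal M:(\rho_i)_i\mapsto\Big(\sum_i\rho_iA_{\kappa_i}\int t^j\chi_i^2\Big)_{0\le j\le m}
\]
is invertible, and $\bar\rho=\mathcal M^{-1}\big((\I/(j+1))_j\big)$ has positive entries. Earlier in time than all of these, place seven more disjoint profiles in the order
\[
\chi_1^{\rm t},\ \chi_1^{\rm f},\ \chi_2^{\rm t},\ \chi_2^{\rm f},\ \chi_3^{\rm t},\ \chi_3^{\rm f},\ \chi^{\rm s}.
\]
Let $\mathsf c_l=\cos(y_1+2\pi l/3)$ for $l=1,2,3$, and let $\mathsf c_0=0$. Then $\sum_l\mathsf c_l=0$ and $\sum_l\mathsf c_l^2=\frac32$.

The unknown $G=(G_R,G_T,G_\varphi)$ consists of a matrix field $O(h^{20})$ and two scalar fields $O(h^{36})$. We associate four kinds of pulses with it. Unless stated otherwise, $c=0$.
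\begin{itemize}
\item[(i)] \emph{Tilting pulses}, which create a slow vertical shear:
\[
\chi=\chi_l^{\rm t},\qquad\kappa=1,\qquad\rho=\rho_l^{\rm t}=h^{18}\big(2+\tfrac12(\mathsf c_l-\mathsf c_{l-1})\big).
\]
\item[(ii)] \emph{Flat pulses}, which use this shear to carry heat horizontally:
\[
\chi=\chi_l^{\rm f},\qquad\kappa=h^{-4},\qquad\rho=2\kappa^{-4}d_l,\qquad d_l=h^{17}+\tfrac23h^{-18}\mathsf c_l\textstyle\int G_T.
\]
\item[(iii)] A \emph{skew pulse}, which carries energy vertically:
\[
\chi=\chi^{\rm s},\qquad\kappa=0,\qquad2\rho=h^{22},\qquad c=\tfrac83h^{-33}d,\qquad d=\textstyle\int G_\varphi\big/\int(\chi^{\rm s})^3.
\]
\item[(iv)] \emph{Stress pulses} $(\chi_i,\kappa_i,\rho_i)$, where
\[
(\rho_i)_i=C_0h^{18}\bar\rho+\mathcal M^{-1}\Big(\big(\textstyle\int t^j\sN_0\big)_j\Big),\qquad
\sN_0=G_R-\displaystyle\sum_l(\chi_l^{\rm t})^2\rho_l^{\rm t}A_1.
\]
The constant $C_0$ is so large that $\rho_i\ge h^{18}$ for all $i$.
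\end{itemize}
Apply Lemma \ref{newton} with $Y_1=Z=0$ at $t=0$ and
\[
\sN=\sN_0-\sum_i\chi_i^2\rho_iA_{\kappa_i},\qquad
D_vY_1=G_T-h^{18}\sum_l(\chi_l^{\rm f})^2d_l\mathsf c_l,\qquad
D_vZ=G_\varphi-(\chi^{\rm s})^3d.
\]
By construction, $Y_1$ and $Z$ vanish at $t=1$, and $\int t^j\sN=-C_0h^{18}\I/(j+1)$ for $j\le m$. So the Newton perturbation vanishes at both endpoints.

We have $Y,Z=O(h^{35})$, and
\begin{equation}\label{sizes}
\sN,\ \psi,\ u,\ \pi,\ B,\ R',\ \na v',\ \rho_i,\ \rho_l^{\rm t}\quad\text{are }O(h^{18}),\text{ with $z$-derivatives }O(h^{20}).
\end{equation}
The hypotheses of Lemma \ref{orr} hold. We estimate $\cE(G)=G+\cD'-\tilde\cD$ using \eqref{newerr}, \eqref{poly}, \eqref{Phi} and \eqref{effective}. Note that $\Psi=y+O(h^{18})$.

For the first component, $R'=-\sN+O(h^{35})$. Each tilting or stress pulse contributes $\chi^2\rho A_\kappa+O(h^{36})$ to $\tilde R$. The flat and skew pulses contribute $O(h^{21})$. Hence $\cE_R=O(h^{21})$.

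For the other two components, observe that $\Delta^{-1}\curl\div(f(y_1)A_1)=2f$ for mean-zero $f$. On the support of $\chi_l^{\rm f}$ we therefore have
\[
\psi=-h^{18}\mathsf c_l+O(h^{20}),\qquad\pa_1v_2'=h^{18}\mathsf c_l+O(h^{20}).
\]
For a flat pulse, $(b_1/b_2)A(b)=\frac12\kappa^4(e_2\otimes e_1+O(h^4))$. So its contribution to $\tilde T_1$ is $h^{18}(\chi_l^{\rm f})^2d_l\mathsf c_l+O(h^{37})$.

For the skew pulse, $b=e_2+O(h^{18})$ and $\mathsf j=(\chi^{\rm s})^3d\,e_2+O(h^{54})$. It contributes $O(h^{54})$ to $\tilde T_1$. All the other pulses have $\mathsf j=0$.

These contributions cancel the terms that we inserted in $D_vY_1$ and $D_vZ$. What remains is
\begin{align*}
\cE_T&=-\pa_2\big(\pi u+(R')^Tu\big)_1-\sum_{\text{(i), (iv)}}\frac{b_1}{b_2}\av{w^2}A(b):\na v'+O(h^{37}),\\
\cE_\varphi&=-\big(\pi u+(R')^Tu\big)_2+O(h^{37}).
\end{align*}
By \eqref{sizes}, the explicit terms are $O(h^{36})$ and have $z$-derivatives $O(h^{38})$.

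Lemma \ref{iter} thus applies with exponents $(20,36,36)$. It gives $G$ for which $\cD'-\tilde\cD$ is negligible. Lemmas \ref{orr} and \ref{absorb} then yield a compatible solution satisfying \eqref{close} and \eqref{outB}.

\subsection{Verification of the remaining inductive estimates}\label{s:verify}

\begin{lem}\label{compare}
Consider two solutions of \eqref{EBR} with $g=1$, the second marked by a star. Put $u=v^*-v$ and $\vartheta=\theta^*-\theta$. Then $D_{v^*}\ba^*-D_v\ba-u\cdot\na\ba$ is a sum of Calder\'on--Zygmund operators applied to
\begin{itemize}
\item[(a)] the function $D_{v^*}\vartheta$;
\item[(b)] products of $\na v^*$ with $\vartheta$, $\ba^*-\ba$ or $D_{v^*}v^*-D_vv$;
\item[(c)] products of $u$ with $\na D_vv$ or $\det\na v$.
\end{itemize}
\end{lem}

\begin{proof}
The expression equals $D_{v^*}(\ba^*-\ba)$. Since $\div v=0$, we have $D_v\det\na v=\cof\na v:\na D_vv$. The form $\cof A:B$ is symmetric on $2\times2$ matrices, and the cofactor matrix of a gradient is divergence-free. Hence
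\[
D_{v^*}(\det\na v^*-\det\na v)=\div\big((\cof\na v^*)^T(D_{v^*}v^*-D_vv)+(\cof\na D_vv)^Tu-u\det\na v\big).
\]
Also $D_{v^*}\pa_1\vartheta=\div(e_1D_{v^*}\vartheta-\vartheta\pa_1v^*)$. Now apply Lemma \ref{divcurl}.
\end{proof}

First compare $(v,\theta)$ with $(v',\theta')$. By \eqref{acc} and \eqref{accdiff}, all the terms in Lemma \ref{compare} are $O(1)$. So $\|D\ba'\|\le3K^{1/2}$.

Next let $v^+=v'+W$. Steps 1--3 of the proof of Lemma \ref{orr} give
\begin{equation}\label{accplus}
D_{v^+}v^+=Dv'+r^0+\mathsf a\cos\zeta+\cO(K^{-1/2}).
\end{equation}
Thus $D_{v^+}v^+-Dv'=\cO(1)$. By \eqref{acc}, \eqref{CZ} and the bound $\div R^+=\cO(K^{-1/2})$, we also get $\|\ba^+-\ba'\|\le h^{-N_*}$. Moreover, $\na v^+$ and $D_{v^+}(\theta^+-\theta')$ are $\cO(K)$. Lemma \ref{compare} and \eqref{CZ} now give
\[
\|D_{v^+}\ba^+\|\le3K^{1/2}+Kh^{-N_*}\le K^{3/2}.
\]

It remains to approximate the acceleration by polynomials. Let $R^\flat=\sum\av{w^2}A(b)$, summed over the pulses. By \eqref{acc} and \eqref{effective},
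\[
Dv'=\ba'-\mathbb P\div R^\flat+O(K^{-1/2}).
\]
Since $DR^\flat=O(1)$, Lemma \ref{divcurl} gives $D\,\mathbb P\div R^\flat=O(1)$. So the field $\ba'-\mathbb P\div R^\flat+r^0$ has $D$-derivative at most $4K^{1/2}$, and its derivatives in $(x,\sigma)$ are $O(1)$. It is continuous across integer times, near which all pulses vanish.

Along a trajectory of $v^+$, the angle $\sigma$ changes at the rate $KW\cdot\na\phi=\cO(1)$. The angle $\zeta$ changes at the rate $k(W^{(2)}+W^{(3)})\cdot\xi=\cO(K^{1/2})$. On a time interval of length $h^{80}/K$, the acceleration \eqref{accplus} therefore equals, up to $\cO(K^{-1/2})$, a constant plus $\mathsf a\cos\zeta$ with all arguments except $\tau$ frozen. If the interval meets two of the short intervals of Step 2, then $\mathsf a$ vanishes on it.

By \eqref{xibounds}, $|\pa_\tau\xi^0|\lesssim|\xi^0|$. Hence $|\pa_\tau^j\mathsf a|\le C_jh^{-N_*}$, with $N_*$ independent of $j$. The variable $\tau$ ranges over an interval of length $h^{80}$, so Taylor's formula of degree $m-1$ has error $\lesssim h^{80m-N_*}$. Choose $m$ with $80m-N_*>80$.

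The value of $m$ affects constants, but not the exponents $N_1,N_*,N$. None of these exponents depends on $\nu$, because $\lambda$ enters only through logarithms and negligible terms. This completes the proof of Proposition \ref{propB}.\qed

\appendix

\section{Conservation below the Yaglom Threshold}\label{s:rigid}

We prove Theorem \ref{rigid} on a bounded time interval. Since $\beta_*(\alpha)<1/5<2\alpha-1$, we may decrease $\beta$ and assume $\beta\le2\alpha-1$. Then
\[
\gamma:=\alpha+\frac{\beta-1}2\in[\beta,1).
\]
Let $f_\ell$ be the convolution of $f$ with $\ell^{-2}\varrho(\cdot/\ell)$, with $\varrho$ as in Section \ref{s:setup}. Put $\mathcal C(f,\tilde f)=(f\tilde f)_\ell-f_\ell\tilde f_\ell$. We use the standard commutator estimates (see \cite{CET})
\begin{equation}\label{CET}
\|\na^j\mathcal C(f,\tilde f)\|\lesssim\ell^{a+\tilde a-j}[f]_{C^{0,a}}[\tilde f]_{C^{0,\tilde a}},\qquad
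\|\mathcal C(f,\tilde f)\|_{L^r}\lesssim\ell\,\|\na f\|\,\|\tilde f\|_{L^r},
\end{equation}
valid for $a,\tilde a\in(0,1]$ and $1\le r\le\infty$. The key point is that the momentum equation gives the temperature extra horizontal regularity.

\begin{lem}\label{virial}
For $0<\ell\le1$ we have $\|\pa_1\theta_\ell\|_{L^2_{t,x}}\lesssim\ell^{\gamma-1}$.
\end{lem}

\begin{proof}
With $\omega_\ell=\curl v_\ell$, the mollified equations give
\[
D_{v_\ell}\omega_\ell=\pa_1\theta_\ell-\curl\div\mathcal C(v,v),\qquad
D_{v_\ell}\pa_1\theta_\ell=-\pa_1v_\ell\cdot\na\theta_\ell-\pa_1\div\mathcal C(v,\theta).
\]
By \eqref{CET},
\[
\Big|\frac d{dt}\int_{\T^2}\omega_\ell\,\pa_1\theta_\ell-\int_{\T^2}|\pa_1\theta_\ell|^2\Big|\lesssim\ell^{2\alpha+\beta-3}=\ell^{2\gamma-2}.
\]
Integrate in time. The boundary terms are $\lesssim\ell^{\alpha+\beta-2}\le\ell^{2\gamma-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
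Let $f\in C^2(\R)$ and $F=f'(\theta_\ell)$. Then
\[
\frac d{dt}\int_{\T^2}f(\theta_\ell)=\int_{\T^2}\na F\cdot\mathcal C(v,\theta),\qquad
\|\na F\|\lesssim\ell^{\beta-1},\qquad\|\pa_1F\|_{L^2_{t,x}}\lesssim\ell^{\gamma-1}.
\]
Put $d=\ell^{1+\beta-\gamma}\ge\ell$ and write $v=v_d+\na^\perp\psi$. Then $\|\na\psi\|\lesssim d^\alpha$, and $\na\psi$ is bounded in $C^\alpha$. By \eqref{CET}, the contribution of $v_d$ to the flux is $\lesssim d^{\alpha-1}\ell^{2\beta}$.

Since $\mathcal C(\na^\perp\psi,\theta)+\mathcal C(\psi,\na^\perp\theta)=\na^\perp\mathcal C(\psi,\theta)$, the contribution of $\na^\perp\psi$ is
\begin{equation}\label{null}
\int_{\T^2}\Big(\pa_1F\,\mathcal C(\psi,\pa_2\theta)-\pa_2F\,\mathcal C(\psi,\pa_1\theta)\Big).
\end{equation}
Each term contains a horizontal derivative of the temperature. We claim that
\begin{equation}\label{claim}
\|\mathcal C(\psi,\pa_1\theta)\|_{L^2_{t,x}}\lesssim d^\alpha\ell^\gamma,\qquad\|\mathcal C(\psi,\pa_2\theta)\|\lesssim d^\alpha\ell^\beta.
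\end{equation}

Let $\ell_j=2^{-j}\ell/C$ with $C$ large, and write $\theta=\theta_{\ell_0}+\sum_{j\ge0}\theta^j$, where $\theta^j=\theta_{\ell_{j+1}}-\theta_{\ell_j}$. For $\theta_{\ell_0}$, the first bound in \eqref{claim} follows from \eqref{CET} and Lemma \ref{virial}. For $\theta^j$, we have $\mathcal C(\psi,\pa_1\theta^j)=(\psi\,\pa_1\theta^j)_\ell$. Only the part of $\psi$ with frequencies comparable to $\ell_j^{-1}$ contributes, and this part is $\lesssim\ell_j^{1+\alpha}$. By Lemma \ref{virial}, the $j$-th term is $\lesssim\ell_j^{\alpha+\gamma}$ in $L^2_{t,x}$. The sum is $\lesssim\ell^{\alpha+\gamma}\le d^\alpha\ell^\gamma$. The second bound follows in the same way from $\|\pa_2\theta_\ell\|\lesssim\ell^{\beta-1}$.

By \eqref{null} and \eqref{claim}, the variation in time of $\int f(\theta_\ell)$ is at most a constant times
\[
d^{\alpha-1}\ell^{2\beta}+d^\alpha\ell^{\beta+\gamma-1}=2\,\ell^{\,2\beta-(1-\alpha)(1+\beta-\gamma)}.
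\]
The exponent is positive exactly when $\beta>\beta_*(\alpha)$. Letting $\ell\to0$ shows that $\int f(\theta)$ is constant. By uniform approximation this holds for all continuous $f$, and \eqref{norms} follows.
\end{proof}

\end{document}
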